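\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\def\IE{{\mathbb E}}
\def\IP{{\mathbb P}}
\def\IR{{\mathbb R}}
\def\IZ{{\mathbb Z}}
\def\cI{{\cal I}}
\def\cV{{\cal V}}
\def\cM{{\cal M}}
\def\cS{{\cal S}}
\def\sC{{\sf C}}
\def\ve{\varepsilon}
\def\wt{\widetilde}
\def\ov{\overline}
\def\cp{{\rm cap}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{center}
{\bf THE LAW OF RANDOM WALK\\ CONDITIONED ON DISCONNECTION}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We condition simple random walk on $\IZ^d$, $d\ge 3$, to disconnect a box of side-length of order $N$ from the boundary of a larger homothetic box. We prove that on the diffusive time scale the conditioned walk is asymptotic in total variation to an explicit recurrent chain, the walk tilted by the equilibrium potential of the box. Inside the box, its trace converges locally to random interlacements at the critical level $u_*$. Before its last visit to the box it travels to a distance of order $N^2$, with a Fr\'echet limit law. We also identify the trajectories of random interlacements conditioned on disconnection. Thus the strategies behind the known lower bounds on the disconnection probabilities are the ones that actually occur.
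\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

What does simple random walk in $\IZ^d$, $d\ge3$, do when it is forced to disconnect a large box from the boundary of a larger one? The exponential rate of decay of the probability of this event is known. In this article we identify the conditional law: the motion of the walk, the local structure of its trace, and the extent of its excursions. These results compute probabilities of order one under a conditioning of probability $e^{-(c+o(1))N^{d-2}}$. They are therefore finer than what large deviation estimates alone can give.

\medskip
Let $P_x$ govern the continuous-time simple random walk $X$ with unit jump rate started at $x$. Let $\cI$ be its trace and $\cV=\IZ^d\setminus\cI$. Fix $M>1$, write $B_N=\{|x|_\infty\le N\}$ and $S_N=\{|x|_\infty=[MN]\}$, and set
\begin{equation}\label{0.1}
A_N=\{\mbox{no path in $\cV$ joins $B_N$ to $S_N$}\},\qquad Q_N=P_0[\,\cdot\,|A_N].
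\end{equation}
Let $\IP$ govern the random interlacements $\cI^u$, $u\ge 0$, of \cite{Sz10}. We write $\cV^u$ for the vacant set, $u_*\in(0,\infty)$ for its percolation threshold, and $A_N^u$ for the event in (\ref{0.1}) with $\cV^u$ in place of $\cV$. The capacity $\kappa_N$ of $B_N$ satisfies $\kappa_N\sim\kappa N^{d-2}$, where $\kappa$ is $\frac1d$ times the Brownian capacity of $[-1,1]^d$. One knows that, as $N\to\infty$,
\begin{align}
\log P_0[A_N]&\sim-u_*\,\kappa_N,\label{0.2}\\
\log \IP[A^u_N]&\sim-(\sqrt{u_*}-\sqrt u)^2\,\kappa_N,\quad\mbox{for $0<u<u_*$}.\label{0.3}
\end{align}
The upper bounds were proved by Sznitman \cite{Sz17} with a critical value $\ov u$ in place of $u_*$. The lower bounds were proved by Li \cite{Li} and by Li and Sznitman \cite{LS} with a critical value $u_{**}$; see also \cite{Short} for a recent short proof in the case of the walk. The equalities $\ov u=u_*=u_{**}$ are due to Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira \cite{DGRST}. The upper bounds were extended to general shapes in \cite{NS}.

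\medskip
The lower bounds of \cite{Li,LS} come from explicit strategies, the {\it tilted walks} and {\it tilted interlacements}, whose possible special role is discussed at length in the Introduction of \cite{Sz17}. However, (\ref{0.2}) and (\ref{0.3}) do not show that the conditioned processes follow these strategies, since measures whose mutual densities are $e^{o(N^{d-2})}$ can be asymptotically singular. The closest result in this direction is due to Chiarini and Nitzschner \cite{CN}. They identified the macroscopic occupation-time profile of interlacements conditioned on disconnection. We know of no earlier result on the law of the conditioned paths.

\medskip
Let $h_N(x)$ be the probability that the walk started at $x$ ever enters $B_N$. The {\it tilted walk}, with law $\wt P_x$, is the recurrent chain with generator
\begin{equation}\label{0.4}
\wt\Delta f(x)=\frac1{2d}\sum_{|y-x|=1}\frac{h_N(y)}{h_N(x)}\,\big(f(y)-f(x)\big).
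\end{equation}
Our main result, Theorem \ref{theo5.1}, states that for every $T>0$,
\begin{equation}\label{0.5}
\lim_N\big\|\,Q_N\big[(X_t)_{t\le TN^2}\in\cdot\,\big]-\wt P_0\big[(X_t)_{t\le TN^2}\in\cdot\,\big]\,\big\|_{\rm TV}=0.
\end{equation}
The distance is taken between laws of lattice paths, with no rescaling. Note that the limiting dynamics involves neither $u_*$ nor $M$.

\medskip
The critical level appears in the trace. Let $h$ be the Brownian equilibrium potential of $[-1,1]^d$. Theorem \ref{theo6.1} shows that when $x\in\IR^d$ satisfies $0<|x|_\infty<1$ or $|x|_\infty>M$, then under $Q_N$,
\begin{equation}\label{0.6}
\mbox{$\cI-[Nx]$ converges in law to $\cI^{u_*h(x)^2}$.}
\end{equation}
Inside the box $h=1$. So the conditioning, which involves no parameter to tune, produces critical interlacements. The same theorem exhibits a length scale much larger than $N$. If $R_N$ is the maximum of $|X_t|$ before the last visit to $B_N$, and $c_0$ is the constant in (\ref{1.1}), then in every dimension $d\ge3$,
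\begin{equation}\label{0.7}
\lim_N Q_N[R_N\le rN^2]=\exp\{-c_0\,u_*\,\kappa^2\,r^{2-d}\},\quad\mbox{for $r>0$}.
\end{equation}
Finally, Theorem \ref{theo7.1} treats interlacements conditioned on $A_N^u$. The number of trajectories entering $B_N$ is $(\sqrt{uu_*}+o(1))\kappa_N$. Any fixed number of them are asymptotic in total variation to independent walks tilted by $\sqrt u+(\sqrt{u_*}-\sqrt u)h_N$.

\medskip
We do not settle the questions that depend on the critical behavior of the vacant set, such as the second-order term in (\ref{0.2}) or the absence of percolation at $u_*$. The proofs are arranged so that they need no information of this kind.

\medskip
Here is an outline of the proof of (\ref{0.5}). Let $\Lambda_t$ be the integral of the equilibrium measure of $B_N$ along the walk up to time $t$; we call it the {\it clock}. For paths that begin and end in $B_N$, the density of the tilted walk is $e^{\Lambda_t}$.

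The first step is to prove that $\Lambda_\infty/\kappa_N\to u_*$ under $Q_N$. By the coarse graining of \cite{Sz17}, disconnection forces a high occupation time on one of a small number of discrete surfaces around $B_N$. We show that such a surface either has a potential uniformly close to $h_N$, in which case its occupation time is close to the clock, or is exponentially too costly. The use of a projection onto the box to compare energies goes back to \cite{Sz15,Sz17}.

The second step exploits the fact that $A_N$ does not depend on the trace in the interior of $B_N$. With the splitting technique of Athreya--Ney and Nummelin \cite{AN,Nu}, we cut the walk near the origin into independent cycles. The event $A_N$ is a symmetric function of these cycles, so they remain exchangeable under $Q_N$. There are of order $N^{d-2}$ of them, and by the first step their joint density with respect to tilted cycles is typically at most $e^{o(N^{d-2})}$. Hence most cycles look tilted, and by exchangeability so do the first ones. This last argument follows the idea of Csisz\'ar's conditional limit theorem \cite{Cs}. For (\ref{0.6}) and (\ref{0.7}) we add a resampling argument in regions on which $A_N$ does not depend. The appearance of interlacements in the trace of an unconditioned tilted walk is known, see \cite{Li,Bo}.

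\medskip
The article is organized as follows. Section 1 fixes notation and states what we need from \cite{Sz17}. Section 2 contains the potential-theoretic alternative, and Section 3 the asymptotics of the clock. Section 4 introduces the cycles. We prove (\ref{0.5}) in Section 5, and (\ref{0.6}), (\ref{0.7}) in Section 6. Section 7 deals with interlacements and ends with open questions.

\medskip
Positive constants $c,c',C$ may change from line to line. They depend on $d$ and $M$, and from Section 4 onward on the parameter $\alpha$ introduced there. Other dependences are indicated. Numbered constants are fixed.

\section{Notation and preliminary facts}

This section collects the facts about random walks and interlacements that we use. It also proves an exponential estimate for potentials of small size.

\medskip
We write $B(x,r)$ for the closed $|\cdot|_\infty$-ball in $\IZ^d$, and $B_r=B(0,r)$. For $K\subseteq\IZ^d$, $\partial K$ and $\partial_iK$ are the outer and inner vertex boundaries, $H_K$ is the entrance time in $K$, and $T_K$ is the exit time from $K$. Measures on $\IZ^d$ are identified with functions. We write $|\mu|$ for the total mass of $\mu$, and $\langle f,f'\rangle=\sum_xf(x)f'(x)$. Note that $A_N$ and $A_N^u$ only depend on the trace in the annulus $\{N\le|x|_\infty\le MN\}$.

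Let $\Delta f(x)=\frac1{2d}\sum_{|y-x|=1}(f(y)-f(x))$. Let $g$ be the Green function and $Gf=\sum_yg(\cdot,y)f(y)$. Then (see \cite{La})
\begin{equation}\label{1.1}
g(x,y)\sim c_0|x-y|^{2-d}\ \mbox{ as $|x-y|\to\infty$},\qquad c_0=\tfrac d2\,\Gamma(\tfrac d2-1)\,\pi^{-d/2}.
\end{equation}
For finite $K$ we denote by $e_K$ its equilibrium measure, by $\cp(K)=|e_K|$ its capacity, and we set $\ov e_K=e_K/\cp(K)$. One has $Ge_K(x)=P_x[H_K<\infty]$. We use freely the invariance principle and the Harnack inequality (\cite{La}, Theorem 1.7.2) in macroscopic domains.

Let $L_x$ be the total time spent by $X$ at $x$. For $V\ge0$ set $G_Vf=G(Vf)$. Kac's moment formula (\cite{MR}, Theorem 3.3.2) gives
\begin{equation}\label{1.2}
E_x\big[e^{\langle V,L\rangle}\big]=\sum_{k\ge0}G_V^k1(x),
\end{equation}
and this is at most $(1-\|GV\|_\infty)^{-1}$ when $\|GV\|_\infty<1$. We set
\[
e_N=e_{B_N},\qquad h_N=Ge_N,\qquad \Lambda_t=\int_0^te_N(X_s)\,ds .
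\]
Since $G_{e_N}^k1=h_N$ for $k\ge1$, we find as in Lemma 1.1 of \cite{Sz17} that
\begin{equation}\label{1.3}
P_x[\Lambda_\infty\ge t]=e^{-t},\quad\mbox{for $x\in B_N$ and $t\ge0$}.
\end{equation}
We have $-\Delta h_N/h_N=e_N$. Hence, for a stopping time $\tau$, on $\{\tau<\infty\}$ and in restriction to the past of $\tau$,
\begin{equation}\label{1.4}
\frac{d\wt P_x}{dP_x}=\frac{h_N(X_\tau)}{h_N(x)}\,e^{\Lambda_\tau}.
\end{equation}
In particular, the tilted walk enters $B_N$ almost surely from any point, so it is recurrent. It is reversible with respect to $h_N^2$.

\medskip
In $\IR^d$ we set $\sC=[-1,1]^d$ and $Um(x)=\int c_0|x-y|^{2-d}m(dy)$. Let $e$ be the equilibrium measure of $\sC$ for this kernel, so that $h=Ue$ and $|e|=\kappa$. The function $h$ is continuous, equals $1$ on $\sC$, and is at most $1$. The measure $e$ is symmetric, and is carried by the open faces of $\sC$, where it has a continuous density. It is classical that $\sup_x|h_N(x)-h(x/N)|\to0$.

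\begin{lemma}\label{lem1.1}
Let $V$ be finitely supported, with $\|G|V|\|_\infty\le3$ and $\|GV\|_\infty\le\ve\le1$. Then
\begin{equation}\label{1.5}
\sup_xE_x\big[\exp\{\langle V,L\rangle/(7\sqrt\ve)\}\big]\le3 .
\end{equation}
\end{lemma}

\begin{proof}
Set $\varphi=GV$, $s=(12\ve)^{-1/2}$, and $W(x)=\frac1{2d}\sum_{|y-x|=1}(\varphi(y)-\varphi(x))^2$. We have $2s\ve\le1$, and $e^a-1\le a+a^2$ for $|a|\le1$. Hence $e^{-s\varphi}\Delta e^{s\varphi}\le-sV+s^2W$. The exponential martingale attached to $e^{s\varphi}$ and Fatou's lemma give
\[
E_x\big[\exp\{s\langle V,L\rangle-s^2\langle W,L\rangle\}\big]\le e^{2s\ve}\le e .
\]
Next, $W=\Delta(\varphi^2)+2\varphi V$ and $\varphi$ vanishes at infinity. By Dynkin's formula, $GW=-\varphi^2+2G(\varphi V)\le6\ve$. So (\ref{1.2}) gives $E_x[e^{s^2\langle W,L\rangle}]\le2$. By the Cauchy--Schwarz inequality, $E_x[e^{s\langle V,L\rangle/2}]\le\sqrt{2e}$. As $s/2\ge1/(7\sqrt\ve)$, the claim follows from Jensen's inequality.
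\end{proof}

We turn to interlacements. The trajectories with label at most $u$ that enter a finite set $K$, seen from their entrance time, form a Poisson process with intensity $uP_{e_K}$. In particular, $\IP[\cI^u\cap K=\emptyset]=e^{-u\,\cp(K)}$. Let $L^u$ be the occupation-time field at level $u$. For $V$ supported in $K$,
\begin{equation}\label{1.6}
\IE\big[e^{\langle V,L^u\rangle}\big]=\exp\big\{uE_{e_K}[e^{\langle V,L\rangle}-1]\big\}=\exp\Big\{u\sum_{k\ge0}\langle V,G_V^k1\rangle\Big\},
\end{equation}
where the second equality holds for $V\ge0$; see (1.38) and (1.40) of \cite{Sz17}.

\medskip
We now state the coarse-graining result of \cite{Sz17}. Given $\Gamma\ge1$ and a large integer $n$, set $\ell=[(\Gamma n\log n)^{1/(d-1)}]$. An $\ell$-box is a set $z+[0,\ell)^d$ with $z\in\ell\IZ^d$, and its {\it enlargement} is $D=z+[-3\ell,4\ell)^d$. Let $v\in\IZ^d$ with $|v|=1$. A {\it column} in direction $v$ consists of all $\ell$-boxes in $\{x\cdot v>n\}\cap B_{(M+1)n}$ with a given projection on $\{x\cdot v=n\}$. This projection, the {\it base}, is required to lie in $B_n$.

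\begin{proposition}[\cite{Sz17}, \cite{DGRST}]\label{prop1.2}
Let $0<u<\gamma<u_*$ and $\Gamma\ge1$. There are numbers $\rho_n\to0$ and events $C_n$, with $n^{2-d}\log\IP[C_n]\to-\infty$, such that the following holds outside $C_n$. Each column, with at most $\rho_n(n/\ell)^{d-1}$ exceptions, either contains a box whose enlargement $D$ satisfies $\langle\ov e_D,L^u\rangle\ge\gamma$, or has its first and last boxes joined by a path in $\cV^u$.
\end{proposition}

This is the combination of Theorem 5.1, Lemma 6.1 and the deterministic implication in the first display of the proof of Theorem 3.2 in \cite{Sz17}, applied with $\gamma<\beta<\alpha<\ov u$, together with the equality $\ov u=u_*$ of \cite{DGRST}.

\section{Measures carried by the columns}

In this section we encode the outcome of Proposition \ref{prop1.2} in a family of measures. The main result, Proposition \ref{prop2.2}, shows that each of them either has nearly the same potential as $e_N$, or has a deficit of energy.

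\medskip
We always take for $n$ the largest integer with $n+2\ell\le N$, so that $n/N\to1$. For large $N$, the first box of each column lies in $B_N$, and the last one lies outside $B_{MN}$. On $A_N^u$, the second alternative of Proposition \ref{prop1.2} is therefore excluded.

Let $\sigma=\chi\,e$, where $\chi$ is continuous, $0\le\chi\le1$, and $\chi$ vanishes near the $(d-2)$-dimensional edges of $\sC$. Then $\sigma$ has a bounded density on $\partial\sC$, and we can choose $|\sigma|$ as close to $\kappa$ as we wish. After division by $n$, the base of a column $j$ spans a half-open cube $F_j$ of side $\ell/n$ in a face of $\sC$. For large $N$ these disjoint cubes cover the support of $\sigma$. We set
\begin{equation}\label{2.1}
w_j=N^{d-2}\sigma(F_j)\le c(\sigma)\,N^{d-2}(\ell/N)^{d-1}.
\end{equation}
Let $\cS_N$ be the family of measures $\mu=\sum_jw_j\,\ov e_{D_j}$, where $j$ runs over all columns with at most $\rho_n(n/\ell)^{d-1}$ exceptions, and $D_j$ is the enlargement of some box of column $j$. There are at most $c(N/\ell)^{d-1}$ columns, each with at most $cN$ boxes. So for large $N$, uniformly in $\mu\in\cS_N$,
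\begin{equation}\label{2.2}
|\cS_N|\le e^{c_1N^{d-2}/\Gamma},\qquad|\mu|=(|\sigma|+o(1))N^{d-2}.
\end{equation}
By Proposition \ref{prop1.2}, for large $N$,
\begin{equation}\label{2.3}
\mbox{on $A_N^u\setminus C_n$, there is $\mu\in\cS_N$ with $\langle\mu,L^u\rangle\ge\gamma|\mu|$}.
\end{equation}

We first study the continuum analogue of $\cS_N$. Let $\pi$ be the nearest-point projection of $\IR^d$ onto $\sC$. Let $\cM$ be the set of measures $m$ on $[-M-1,M+1]^d$ whose image $\pi_*m$ satisfies $\pi_*m\le e$. It is compact for the weak topology. For $\eta>0$, we write $U^\eta$ for the operator $U$ with the kernel replaced by $c_0(|x-y|\vee\eta)^{2-d}$.

\begin{lemma}\label{lem2.1}
For $m\in\cM$ one has $Um\le1$. As $\eta\to0$, $U^\eta m\to Um$ uniformly in space and in $m\in\cM$. The map $m\mapsto Um$ is continuous from $\cM$ to the supremum norm. Finally, $\int Um\,dm<\kappa$ unless $m=e$.
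\end{lemma}

\begin{proof}
By convexity of $\sC$, for all $y,y'\in\IR^d$,
\begin{equation}\label{2.4}
|y-y'|^2\ge|\pi y-\pi y'|^2+|(y-\pi y)-(y'-\pi y')|^2 .
\end{equation}
The kernels of $U$ and $U-U^\eta$ are non-increasing functions of the distance. Hence $Um(x)\le Ue(\pi x)=1$, and $0\le(U-U^\eta)m(x)\le(U-U^\eta)e(\pi x)$. The last quantity tends to $0$ uniformly by Dini's theorem, since $h$ is continuous. The map $m\mapsto U^\eta m$ is continuous for the supremum norm, and hence so is $m\mapsto Um$.

Similarly, $\int Um\,dm\le\int U(\pi_*m)\,d(\pi_*m)\le\int Ue\,de=\kappa$. Suppose that both inequalities are equalities. The second one gives $\pi_*m=e$. By the first one and (\ref{2.4}), $y-\pi y$ is $m$-a.e.\ equal to a fixed vector. This vector is a non-negative multiple of the outer normal of each face of $\sC$, so it is zero. Thus $m=\pi_*m=e$.
\end{proof}

\begin{proposition}\label{prop2.2}
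For each $\ve>0$ there is $\delta=\delta(\ve)>0$ with the following property. For any choice of $\sigma$, $\Gamma$ and $\rho_n\to0$, one has $\limsup_N\max_{\mu\in\cS_N}\|G\mu\|_\infty\le1$, and for large $N$ each $\mu\in\cS_N$ satisfies
\begin{equation}\label{2.5}
\|G\mu-h_N\|_\infty\le\ve\qquad\mbox{or}\qquad\langle\mu,G\mu\rangle\le(\kappa-\delta)N^{d-2}.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem2.1}, the set $\{m\in\cM:\|Um-h\|_\infty\ge\ve/2\}$ is compact. On this set the energy $\int Um\,dm$ is continuous and smaller than $\kappa$. We choose $\delta$ so that it is at most $\kappa-2\delta$ there.

Consider any $\mu_N\in\cS_N$, along any sequence $N\to\infty$. Let $m_N$ be the image of $N^{2-d}\mu_N$ under $x\mapsto x/N$. Along a subsequence $m_N$ converges weakly to some $m$. The projection of $D_j/N$ lies within distance $o(1)$ of $F_j$, so $\pi_*m=\sigma$ and $m\in\cM$. We claim that along this subsequence
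\begin{equation}\label{2.6}
\sup_{x\in\IZ^d}|G\mu_N(x)-Um(x/N)|\to0 .
\end{equation}
For $r\ge\ell$, at most $c(r/\ell)^{d-1}$ of the sets $D_j$ meet $B(x,r)$. Moreover, $G\ov e_{D_j}(x)\le c\,(\ell\vee{\rm dist}(x,D_j))^{2-d}$. We use (\ref{2.1}) and sum over dyadic $r$ between $\ell$ and $2\eta N$. For large $N$, the $D_j$ that meet $B(x,\eta N)$ contribute at most
\[
\sum_rc(\sigma)\,(r/\ell)^{d-1}N^{d-2}(\ell/N)^{d-1}r^{2-d}=\sum_rc(\sigma)\,\frac rN\le c'(\sigma)\,\eta
\]
to $G\mu_N(x)$. They also contribute at most $c'(\sigma)\eta$ to $U^\eta m_N(x/N)$. By (\ref{1.1}), the contributions of the other $D_j$ to these two quantities differ by $o(1)$, uniformly in $x$. Now $U^\eta m_N\to U^\eta m$ uniformly. Letting $\eta\to0$ and using Lemma \ref{lem2.1}, we get (\ref{2.6}).

It follows that $\limsup\|G\mu_N\|_\infty\le1$, that $\limsup\|G\mu_N-h_N\|_\infty\le\|Um-h\|_\infty$, and that $N^{2-d}\langle\mu_N,G\mu_N\rangle\to\int Um\,dm$. By the choice of $\delta$, (\ref{2.5}) holds eventually along the subsequence. Since the initial sequence was arbitrary, the proposition follows.
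\end{proof}

\section{The clock under disconnection}

We now show that disconnection with a slow clock is exponentially less likely than disconnection. The second estimate below is close in spirit to the main result of \cite{CN}. We prove it here because the argument is short and prepares the case of the walk.

\begin{theorem}\label{theo3.1}
For $\ve_0>0$ and $0<u<u_*$,
\begin{align}
\limsup_NN^{2-d}\log P_0\big[A_N,\ \Lambda_\infty\le(u_*-\ve_0)\kappa_N\big]&<-u_*\kappa,\label{3.1}\\
\limsup_NN^{2-d}\log\IP\big[A^u_N,\ \langle e_N,L^u\rangle\le(u_*-\ve_0)\kappa_N\big]&<-(\sqrt{u_*}-\sqrt u)^2\kappa.\label{3.2}
\end{align}
\end{theorem}

\begin{proof}
Given $\ve\le 1$, we call $\mu\in\cS_N$ {\it near} if the first alternative of (\ref{2.5}) holds, and {\it far} otherwise. For large $N$, Lemma \ref{lem1.1} applies to $V=\mu-e_N$ whenever $\mu$ is near.

\medskip
We begin with (\ref{3.2}). Set $I=(\sqrt{u_*}-\sqrt u)^2\kappa$ and $a=1-\sqrt{u/u_*}$. We will choose $\gamma$ and $\sigma$ with $\gamma|\sigma|>(u_*-\ve_0/2)\kappa$. If $\mu$ is near, then on the event in (\ref{3.2}) the inequality $\langle\mu,L^u\rangle\ge\gamma|\mu|$ implies that $\langle\mu-e_N,L^u\rangle\ge\frac12\ve_0\kappa N^{d-2}$. By (\ref{1.5}) and (\ref{1.6}) with $K=B_{(M+2)N}$, the latter has probability at most
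\[
\exp\{(cu-\ve_0\kappa/(14\sqrt\ve))N^{d-2}\}.
\]
We fix $\ve$ so that this is at most $e^{-(I+1)N^{d-2}}$. This determines $\delta$.

Let $\mu$ be far, and set $b=1\vee\|G\mu\|_\infty=1+o(1)$. For $k\ge1$ we have $G_\mu^k1\le b^{k-1}G\mu$. So (\ref{1.6}) with $V=a\mu$ gives
\[
\IP\big[\langle\mu,L^u\rangle\ge\gamma|\mu|\big]\le\exp\Big\{-a\gamma|\mu|+ua|\mu|+\frac{ua^2}{1-ab}\,(\kappa-\delta)N^{d-2}\Big\}.
\]
Divide the exponent by $N^{d-2}$, let $N\to\infty$, and then let $\gamma\to u_*$ and $|\sigma|\to\kappa$. The limit is $-I-ua^2\delta/(1-a)$. We fix $\gamma$ and $\sigma$ so that the limit in $N$ is smaller than $-I$, and then take $\Gamma$ large. Now (\ref{3.2}) follows from (\ref{2.2}), (\ref{2.3}) and a union bound.

\medskip
We turn to (\ref{3.1}). Fix $\ve\le 1$ with $\ve_0\kappa/(14\sqrt\ve)\ge u_*\kappa+1$, and let $\delta=\delta(\ve)$. We only consider $\sigma$ with $|\sigma|>\kappa-\delta/2$. Let $\mu$ be far and $b$ as above. Since $g\ge cN^{2-d}$ on the support of $\mu$, we have on this support, for large $N$,
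\[
G_\mu^21=b\,G\mu-G\big(\mu\,(b-G\mu)\big)\le b^2-cN^{2-d}\big(b|\mu|-\langle\mu,G\mu\rangle\big)\le1-c'\delta .
\]
Hence $\|G_\mu^k1\|_\infty\le C(\delta)(1-c'\delta)^{k/2}$ for all $k$. By (\ref{1.2}) there is $\theta=\theta(\delta)>1$ such that, for large $N$,
\begin{equation}\label{3.3}
E_0\big[e^{\theta\langle\mu,L\rangle}\big]\le C(\delta),\quad\mbox{for all far $\mu$}.
\end{equation}
We now choose the remaining parameters in the following order:
\begin{itemize}
\item $t<u_*\kappa$ with $t>(u_*-\ve_0/2)\kappa$ and $\theta t>u_*\kappa$;
\item $\gamma<u_*$, $\sigma$ and $\eta>0$ with $\gamma|\sigma|-\eta>t$;
\item $u<\gamma$ and $\Gamma$ with $u\kappa+c_1/\Gamma<\eta/4$ and $c_1/\Gamma<1\wedge(\theta t-u_*\kappa)$.
\end{itemize}

We add to the interlacements an independent two-sided trajectory, with a label uniform in $[0,u]$. Its forward part $X$ has law $P_0$. Its backward part is an independent walk from $0$, conditioned never to return to $0$. Let $n_0$ be the number of trajectories with label at most $u$ that visit $0$. By the Mecke formula, the enlarged configuration has density $n_0/\IE[n_0]$ with respect to $\IP$. This density is square integrable. So $C_n$ has probability at most $c(u)\IP[C_n]^{1/2}$ for the enlarged configuration, and (\ref{2.3}) applies to it.

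Away from $0$, its occupation-time field is $L+L'$, where $L$ belongs to $X$ and $L'$ is independent of $X$. The law of the backward part is at most $g(0,0)P_0$. For large $N$ we have $\|G\mu\|_\infty\le2$. So by (\ref{1.2}) and (\ref{1.6}), the expectation of $e^{\langle\mu,L'\rangle/4}$ is at most $2g(0,0)e^{u|\mu|/2}$. By (\ref{2.2}) and the choice of $u$ and $\Gamma$, the event
\[
{\cal G}=\big\{\langle\mu,L'\rangle\le\eta N^{d-2}\mbox{ for all }\mu\in\cS_N\big\}
\]
has probability at least $\frac12$ for large $N$. It is independent of $X$.

If $X$ realizes $A_N$, then the enlarged configuration realizes $A_N^u$. If in addition ${\cal G}$ occurs and $C_n$ does not, then $\langle\mu,L\rangle\ge tN^{d-2}$ for some $\mu\in\cS_N$. When $\mu$ is far we use (\ref{3.3}). When $\mu$ is near and $\Lambda_\infty\le(u_*-\ve_0)\kappa_N$, we have $\langle\mu-e_N,L\rangle\ge\frac12\ve_0\kappa N^{d-2}$, and we use (\ref{1.5}). So the probability in (\ref{3.1}) is at most
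\[
2c(u)\,\IP[C_n]^{1/2}+2e^{c_1N^{d-2}/\Gamma}\big(C(\delta)\,e^{-\theta tN^{d-2}}+3e^{-(u_*\kappa+1)N^{d-2}}\big).
\]
This proves (\ref{3.1}).
\end{proof}

By (\ref{1.3}) and (\ref{0.2}), $Q_N[\Lambda_\infty\ge(u_*+\ve_0)\kappa_N]\to0$. With (\ref{3.1}) and (\ref{0.2}), we conclude that
\begin{equation}\label{3.4}
\Lambda_\infty/\kappa_N\to u_*\quad\mbox{in $Q_N$-probability}.
\end{equation}

\section{Cycles and transfer of estimates}

In this section we cut the walk into independent cycles. The main result, Proposition \ref{prop4.2}, shows that events which are exponentially unlikely for tilted cycles are unlikely under $Q_N$.

\medskip
Fix $\alpha\in(0,\frac14)$, and set $B=B_{\alpha N}$ and $B'=B_{2\alpha N}$. Write $\pi_x(z)=P_x[X_{T_{B'}}=z]$. By the Harnack inequality, there is $p\in(0,1)$, independent of $N$, such that $\pi_x\ge p\,\pi_0$ for all $x\in B$.

After time $T_{B'}$ the walk makes successive {\it visits}. Each runs from an entrance in $B$ to the next exit from $B'$. Given the walk, we mark the visits independently, a visit from $x$ to $z$ being marked with probability $p\,\pi_0(z)/\pi_x(z)$. We keep the notation $P_0$, $Q_N$, $\wt P_0$ for the measures extended in this way. Under $P_0$, given the past at the start $x$ of a visit, the probability that it is marked and follows the path $\omega$, ending at $z$, is
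\begin{equation}\label{4.1}
p\,\pi_0(z)\,P_x[\,d\omega\,|\,X_{T_{B'}}=z].
\end{equation}
So a visit is marked with probability $p$, and the endpoint of a marked visit has law $\pi_0$, independently of the past.

We remove from the walk its initial piece up to time $T_{B'}$, and all marked visits. What remains is a finite number $K\ge0$ of finite paths $W_1,\dots,W_K$, the {\it cycles}, followed by an infinite path $W_\infty$. Consider a walk with initial law $\pi_0$, stopped at the start of its first marked visit. Let $\nu$ be its law restricted to the event that such a visit exists, and $\nu_\infty$ its law restricted to the complement. By (\ref{4.1}) and the strong Markov property,
\begin{equation}\label{4.2}
P_0\big[K=k,\ (W_1,\dots,W_k,W_\infty)\in\cdot\,\big]=\nu^{\otimes k}\otimes\nu_\infty .
\end{equation}
Given $(K,W_1,\dots,W_K,W_\infty)$, the removed pieces are independent {\it bridges}, that is, walks run until they exit $B'$ and conditioned on their endpoints.

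The removed pieces lie in $B_{N-1}$, so they affect neither $A_N$ nor the clock. Moreover, $A_N$ is invariant under permutations of the cycles. Therefore,
\begin{equation}\label{4.3}
\begin{array}{l}
\mbox{under $Q_N$ and given $K$, the cycles are exchangeable, and the}\\
\mbox{removed pieces have the same conditional law as under $P_0$.}
\end{array}
\end{equation}

Write $\Lambda(w)$ for the increment of the clock along a path $w$, and set
\[
\wt\nu=e^{\Lambda}\nu,\qquad\wt\nu_\infty=e^\Lambda\nu_\infty,\qquad m_N=\wt\nu(\Lambda).
\]
The tilted walk is recurrent, and has the same jump rates as $X$ in $B'$. The function $h_N$ equals $1$ at both ends of a cycle. By (\ref{1.4}), $\wt\nu$ is a probability measure. Under $\wt P_0$ there are infinitely many cycles, they are i.i.d.\ with law $\wt\nu$, and the removed pieces are the same bridges as above.

\begin{lemma}\label{lem4.1}
For large $N$, one has $P_0[K\ge k]\le e^{-ck}$ and $\wt\nu(e^{c\Lambda})+\wt\nu_\infty(e^{c\Lambda})\le C$.
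\end{lemma}

\begin{proof}
From $\partial B'$, the walk avoids $B$ forever with probability at least $c$. This gives the first bound.

For $x\in B_N$ we have $P_x[H_B<\infty]\ge2c'$. Choose $t_0$ with $e^{-t_0}\le c'$. By (\ref{1.4}) and (\ref{1.3}),
\[
\wt P_x[\Lambda_{H_B}<t_0]\ge P_x[H_B<\infty,\ \Lambda_\infty<t_0]\ge c' .
\]
When the clock first reaches a positive multiple of $t_0$, the walk is on $\partial_iB_N$. The current cycle then ends before the clock gains another $t_0$, with conditional probability at least $c'p$. Hence $\wt\nu(\Lambda\ge t)\le Ce^{-ct}$. Applying (\ref{1.4}) at the time when the clock reaches $t$, we also get $\nu_\infty(\Lambda\ge t)\le e^{-t}\,\wt\nu(\Lambda\ge t)$. The second bound follows.
\end{proof}

\begin{proposition}\label{prop4.2}
Let $E_{N,k}$ be measurable sets of sequences $(w_1,\dots,w_k,w_\infty)$. Assume that for each $R<\infty$,
\[
\limsup_NN^{2-d}\log\max_{k\le RN^{d-2}}(\wt\nu^{\otimes k}\otimes\wt\nu_\infty)(E_{N,k})<0 .
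\]
Then $Q_N[(W_1,\dots,W_K,W_\infty)\in E_{N,K}]\to0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem4.1} and (\ref{0.2}), there is $R$ such that
\begin{equation}\label{4.4}
Q_N[K>RN^{d-2}]\to0 .
\end{equation}
By (\ref{4.2}), the density of $\nu^{\otimes k}\otimes\nu_\infty$ with respect to $\wt\nu^{\otimes k}\otimes\wt\nu_\infty$ is $e^{-\Lambda_\infty}$. So by (\ref{3.4}), for any $\ve_0>0$ the probability in question is at most
\[
o(1)+\frac{e^{-(u_*-\ve_0)\kappa_N}}{P_0[A_N]}\sum_{k\le RN^{d-2}}(\wt\nu^{\otimes k}\otimes\wt\nu_\infty)(E_{N,k}).
\]
By (\ref{0.2}), the prefactor is $e^{(\ve_0\kappa+o(1))N^{d-2}}$. We conclude by taking $\ve_0$ small.
\end{proof}

\begin{corollary}\label{cor4.3}
Let $\Phi_N\ge0$ be functionals of a path such that $\wt\nu(e^{s\Phi_N})+\wt\nu_\infty(e^{s\Phi_N})$ is bounded in $N$, for some $s>0$. Then, in $Q_N$-probability,
\begin{equation}\label{4.5}
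N^{2-d}\Big(\sum_{i\le K}\Phi_N(W_i)-K\,\wt\nu(\Phi_N)\Big)\to0,\qquad N^{2-d}\,\Phi_N(W_\infty)\to0 .
\end{equation}
Moreover, $Km_N/\kappa_N\to u_*$ in $Q_N$-probability, and $Q_N[K\ge cN^{d-2}]\to1$.
\end{corollary}

\begin{proof}
For $k\le RN^{d-2}$, a deviation of size $\eta N^{d-2}$ in either expression has $\wt\nu^{\otimes k}\otimes\wt\nu_\infty$-measure at most $C'e^{-c'N^{d-2}}$, with constants that do not depend on $k$ or $N$. This follows from the exponential Chebyshev inequality. So (\ref{4.5}) follows from Proposition \ref{prop4.2}. By Lemma \ref{lem4.1} we can take $\Phi_N=\Lambda$, and $m_N\le C$. The last two claims then follow from (\ref{3.4}).
\end{proof}

\section{The conditioned walk}

We now prove the main result (\ref{0.5}). Exchangeability is what lets us pass from typical cycles to the first ones.

\begin{theorem}\label{theo5.1}
Let $d\ge3$, $M>1$ and $T>0$. The total variation distance between the laws of $(X_t)_{t\le TN^2}$ under $Q_N$ and under $\wt P_0$ tends to $0$ as $N\to\infty$.
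\end{theorem}

\begin{proof}
We use the cycles with $\alpha=\frac18$. Fix $m\ge1$, and let $E_N$ be arbitrary measurable sets of $m$-tuples of cycles. On $\{K\ge m\}$ define
\[
Y_N=\frac1{[K/m]}\sum_{j=1}^{[K/m]}1\big\{(W_{(j-1)m+1},\dots,W_{jm})\in E_N\big\},
\]
and set $Y_N=0$ otherwise. Under $\wt\nu^{\otimes k}$ the indicators are i.i.d. When $k\ge cN^{d-2}$, Hoeffding's inequality shows that their average deviates from $\wt\nu^{\otimes m}(E_N)$ by more than $\eta$ with probability at most $2e^{-c(\eta,m)N^{d-2}}$. By Proposition \ref{prop4.2} and Corollary \ref{cor4.3}, $Y_N-\wt\nu^{\otimes m}(E_N)\to0$ in $Q_N$-probability. On the other hand, by (\ref{4.3}),
\[
E_{Q_N}[Y_N]=Q_N\big[K\ge m,\ (W_1,\dots,W_m)\in E_N\big].
\]
Since $0\le Y_N\le1$, and the sets $E_N$ are arbitrary, we conclude that
\begin{equation}\label{5.1}
\sup_E\big|\,Q_N\big[K\ge m,\ (W_1,\dots,W_m)\in E\big]-\wt\nu^{\otimes m}(E)\,\big|\to0 .
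\end{equation}

Let $\tau_m$ be the time at which the $m$-th cycle ends. The path $(X_t)_{t\le\tau_m}$ is obtained from $(W_1,\dots,W_m)$ by inserting independent bridges. These have the same conditional law under $Q_N$ and under $\wt P_0$. By (\ref{5.1}), the total variation distance between the two laws of this path tends to $0$.

At least $m-1$ visits are completed before $\tau_m$. Under $\wt P_0$, given the past, each visit lasts at least $cN^2$ with probability at least $\frac12$. Hence $\limsup_N\wt P_0[\tau_m\le TN^2]$ tends to $0$ as $m\to\infty$. The theorem follows.
\end{proof}

\section{Local picture and far excursions}

A given cycle visits a given site, or reaches distance $N^2$, with probability of order $N^{2-d}$. Such events are invisible in (\ref{5.1}). In this section we handle them by resampling the walk in regions on which $A_N$ does not depend.

\begin{theorem}\label{theo6.1}
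Let $d\ge3$ and $M>1$.

{\rm (a)} Let $x\in\IR^d$ satisfy $0<|x|_\infty<1$ or $|x|_\infty>M$, and let $y=[Nx]$, with integer parts taken coordinatewise. For every finite $F\subset\IZ^d$,
\begin{equation}\label{6.1}
\lim_NQ_N[\cI\cap(y+F)=\emptyset]=\exp\{-u_*h(x)^2\,\cp(F)\}.
\end{equation}
In particular, {\rm(\ref{0.6})} holds.

{\rm (b)} For every $r>0$, {\rm(\ref{0.7})} holds.
\end{theorem}

\begin{proof}
We treat both parts together, using three sets $D$, $D^+$ and $F_N$.

In case (a), we choose $\alpha$ so small that $x+[-3\alpha,3\alpha]^d$ meets neither $[-3\alpha,3\alpha]^d$ nor $\{1\le|\cdot|_\infty\le M\}$. We set
\[
D=B(y,\alpha N),\qquad D^+=\partial B(y,2\alpha N),\qquad F_N=y+F .
\]
In case (b), we take $\alpha=\frac18$, and set
\[
D=\partial B_{3MN},\qquad D^+=B_{2MN},\qquad F_N=\{z:|z|>rN^2\}.
\]
Constants in this proof may depend on $x$, $F$ and $r$.

We consider the successive pieces of the walk that run from an entrance in $D$ to the next entrance in $D^+$. Those of finite duration are called {\it passages}. A passage meets neither the annulus $\{N\le|z|_\infty\le MN\}$ nor $B'\cup\partial B'$. So it is part of one of the paths $W_1,\dots,W_K,W_\infty$.

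\medskip\noindent
{\it Step 1: resampling.} Condition on the endpoints of the passages and on the rest of the walk. Under $P_0$ the passages are then independent, each being a walk conditioned on its endpoints. The same holds under $Q_N$, because $A_N$ is determined by the conditioning. It also holds under $\wt P_0$, by (\ref{1.4}), because the clock does not run during a passage. Let $\psi_j$ be the conditional probability that the $j$-th passage meets $F_N$. It only depends on the endpoints of this passage, and
\begin{equation}\label{6.2}
Q_N[\mbox{no passage meets }F_N]=E_{Q_N}\Big[\prod_j(1-\psi_j)\Big].
\end{equation}
We claim that
\begin{equation}\label{6.3}
\psi_j\le CN^{2-d}.
\end{equation}
Let the passage go from $z$ to $z'$, and set $q(\cdot)=P_\cdot[H_{D^+}<\infty,X_{H_{D^+}}=z']$. By the Harnack inequality, $\max_Dq\le Cq(z)$. In case (a) we have $z\in\partial_iD$. The walk from $z$ hits $F_N\subseteq D$ with probability at most $CN^{2-d}$, and (\ref{6.3}) follows from the strong Markov property. In case (b), a walk started in $F_N$ must enter $D$ before $D^+$, and it does so with probability at most $C(N/N^2)^{d-2}$. Hence $q\le CN^{2-d}q(z)$ on $F_N$, and (\ref{6.3}) follows again.

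\medskip\noindent
{\it Step 2: law of large numbers.} For a path $w$, let $J(w)$ be its number of passages, and let $\Phi_N(w)$ be $N^{d-2}$ times the sum of the $\psi_j$ over these passages. By (\ref{6.3}), $\Phi_N\le CJ$.

If $z$ is a possible final point of a passage, (\ref{1.4}) gives $\wt P_z[H_B<H_D]\ge P_z[H_B<H_D]\ge c$. So $J$ has an exponential tail under $\wt\nu$, uniformly in $N$. The same is true under $\nu_\infty$, because after each passage the simple random walk makes no further passage with probability at least $c$. By H\"older's inequality and Lemma \ref{lem4.1}, $\wt\nu_\infty(e^{c'J})\le C$. Thus Corollary \ref{cor4.3} applies to $\Phi_N$.

Let $\lambda_N=N^{2-d}\,\wt\nu(\Phi_N)\le CN^{2-d}$. This is the expected number of passages that meet $F_N$ in a tilted cycle. By (\ref{4.4}) and Corollary \ref{cor4.3}, $m_N\ge c$ for large $N$, and in $Q_N$-probability,
\begin{equation}\label{6.4}
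\sum_j\psi_j-u_*\,\frac{\kappa_N\lambda_N}{m_N}\to0,\qquad\sum_{\mbox{\scriptsize passages $j$ in $W_\infty$}}\psi_j\to0 .
\end{equation}
If $\kappa_N\lambda_N/m_N$ has a limit $\lambda$, then by (\ref{6.2}), (\ref{6.3}) and (\ref{6.4}),
\begin{equation}\label{6.5}
Q_N[\mbox{no passage meets }F_N]\to e^{-u_*\lambda}.
\end{equation}

\medskip\noindent
{\it Step 3: computation of $\lambda$.} Fix $N$, and run the tilted walk for a long time. By the law of large numbers for the cycles, the number of passages that meet $F_N$, divided by the clock, tends to $\lambda_N/m_N$. By the ratio ergodic theorem, the time spent at a site $z$, divided by the clock, tends to $h_N(z)^2/\langle e_N,h_N^2\rangle=h_N(z)^2/\kappa_N$.

Set $(E,E')=(F_N,D^+)$ in case (a), and $(E,E')=(D^+,F_N)$ in case (b). In both cases, the passages that meet $F_N$ correspond one-to-one to the jumps from $E$ after which the walk enters $E'$ before $E$. We count these jumps with (\ref{0.4}) and (\ref{1.4}), and obtain
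\begin{equation}\label{6.6}
\frac{\kappa_N\lambda_N}{m_N}=\sum_{z\in E}h_N(z)\,\frac1{2d}\sum_{|z'-z|=1}E_{z'}\big[h_N(X_{H_{E'}}),\ H_{E'}<H_E\big].
\end{equation}

In case (a), $h_N$ is harmonic in $B(y,2\alpha N)$. By optional stopping, the expectation in (\ref{6.6}) equals $h_N(z')-E_{z'}[h_N(X_{H_E}),H_E<H_{E'}]$. For fixed $z'-y$, it tends to $h(x)P_{z'-y}[H_F=\infty]$. Hence $\lambda=h(x)^2\cp(F)$. Every visit to $F_N$ takes place during a passage, so (\ref{6.5}) gives (\ref{6.1}). By inclusion--exclusion, the probabilities in (\ref{6.1}) determine the finite-dimensional distributions, and (\ref{0.6}) follows.

In case (b), (\ref{1.1}) shows that $h_N(X_{H_{E'}})=(1+o(1))\,c_0\kappa_N(rN^2)^{2-d}$, uniformly. From $E'$ the walk returns to $E$ with probability $o(1)$. Hence $\frac1{2d}\sum_{z'}P_{z'}[H_{E'}<H_E]=(1+o(1))\,e_E(z)$, uniformly in $z\in E$. Finally, $\langle h_N,e_E\rangle=\langle e_N,Ge_E\rangle=\kappa_N$. Therefore
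\[
\lambda=\lim_Nc_0\,\kappa_N^2\,(rN^2)^{2-d}=c_0\,\kappa^2r^{2-d}.
\]
The event $\{R_N>rN^2\}$ occurs exactly when $F_N$ is met by a passage that precedes the last visit to $B_N$. The other passages belong to $W_\infty$. By (\ref{6.4}), they meet $F_N$ with vanishing $Q_N$-probability. So (\ref{0.7}) follows from (\ref{6.5}).
\end{proof}

\section{The conditioned interlacements}

For interlacements the trajectories themselves play the role of the cycles. Let $0<u<u_*$, and set $f_N=\sqrt u+(\sqrt{u_*}-\sqrt u)h_N$. Let $\wt P^u$ be the law of the chain with initial law $\ov e_{B_N}$ and with generator (\ref{0.4}), where $h_N$ is replaced by $f_N$. Let $Z_1,\dots,Z_{K^u}$ be the trajectories with label at most $u$ that enter $B_N$. They are listed by increasing labels and seen from their entrance time.

\begin{theorem}\label{theo7.1}
Under $\IP[\,\cdot\,|A_N^u]$, the ratio $K^u/\kappa_N$ tends to $\sqrt{uu_*}$ in probability. For every $m\ge1$, the total variation distance between the law of $(Z_1,\dots,Z_m)$ and $(\wt P^u)^{\otimes m}$ tends to $0$.
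\end{theorem}

\begin{proof}
Let $a=1-\sqrt{u/u_*}$. Then $-\Delta f_N/f_N=a\,e_N$. By (\ref{1.2}), $f_N(x)=\sqrt u\,E_x[e^{a\Lambda_\infty}]$. Hence the martingale $\frac{f_N(X_t)}{f_N(X_0)}e^{a\Lambda_t}$ is uniformly integrable, and $\wt P^u=(1-a)\,e^{a\Lambda_\infty}P_{\ov e_{B_N}}$. Define
\[
\wt\IP=\exp\big\{a\langle e_N,L^u\rangle-(\sqrt{uu_*}-u)\kappa_N\big\}\,\IP .
\]
By (\ref{1.6}) this is a probability measure. Under $\wt\IP$, the variable $K^u$ is Poisson with mean $\sqrt{uu_*}\,\kappa_N$, and given $K^u$ the $Z_i$ are i.i.d.\ with law $\wt P^u$.

Note that $au_*-(\sqrt{uu_*}-u)=(\sqrt{u_*}-\sqrt u)^2$. So by (\ref{3.2}) and (\ref{0.3}), for any $\ve_0>0$ and any events $E_N$,
\[
\IP[E_N\,|\,A_N^u]\le o(1)+e^{(a\ve_0\kappa+o(1))N^{d-2}}\,\wt\IP[E_N].
\]
Thus events of $\wt\IP$-probability at most $e^{-cN^{d-2}}$, for some $c>0$, have vanishing conditional probability. With the exponential bounds for Poisson variables, this gives the first claim. The event $A_N^u$ does not depend on the order of the labels, so given $K^u$ the $Z_i$ are exchangeable under $\IP[\,\cdot\,|A_N^u]$. The second claim now follows by the argument that led to (\ref{5.1}).
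\end{proof}

\begin{remark}\rm ~

\medskip\noindent
1) Sections 4 to 6 only use three properties of $A_N$: it depends on the trace in the annulus alone, it satisfies the lower bound in (\ref{0.2}), and it satisfies (\ref{3.4}). The results of these sections hold for any sequence of events with these properties, with any positive constant in place of $u_*$.

\medskip\noindent
2) We expect (\ref{0.6}) to hold also when $1\le|x|_\infty\le M$. The resampling in Section 6 is not available at such points, and we have not proved it there.

\medskip\noindent
3) By (\ref{0.6}), the vacant set inside the box is locally critical under $Q_N$. Whether it contains components of macroscopic size remains open. This question is tied to the behavior of $\cV^u$ at $u=u_*$.

\medskip\noindent
4) It would be interesting to prove the analogue of (\ref{0.5}) for the ``Swiss cheese'' problem of \cite{BBH}, where the walk is conditioned to have a small range. In that problem there is no region in which the walk can be resampled freely. \hfill$\square$
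\end{remark}

\end{document}
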